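\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title[The focusing cubic NLS with arbitrary smooth data]
{Global existence and exact controllability for the focusing cubic Schr\"odinger equation on the line with arbitrary smooth data}
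\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the focusing cubic Schr\"odinger equation on the real line has a global smooth solution for every smooth initial datum, whatever its size and its behavior at infinity. In fact, the state can be prescribed freely at any locally finite set of times. In particular, any smooth function can be driven exactly to any other one, in any time and without a source term. The proof alternates the Marchenko transforms based at $+\infty$ and at $-\infty$. Each of them linearizes the equation on a half-line, where a Runge type theorem is available. The focusing sign is essential: for the defocusing equation, we give smooth data with arbitrarily fast decay that admit no smooth solution on any time interval. Applications to time-periodic solutions, to the binormal flow and to the Heisenberg equation are included.
\end{abstract}

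\maketitle

\textbf{2020 Mathematics Subject Classification: 35Q55, 35A01, 93B05, 37K15}

\medskip

\textbf{Keywords:} nonlinear Schr\"odinger equation; unbounded data; exact controllability; Runge approximation; Marchenko equation; Weyl function.

\tableofcontents

\section{Introduction}

Let $q$ be a complex-valued function of $(x,t)\in\R^2$. We study the Cauchy problem for the focusing cubic Schr\"odinger equation
\begin{align}
i\p_tq+\p_x^2q+2|q|^2q&=0, && x\in\R,\ t\in\R, \label{NLS}\\
q(x,0)&=q_0(x), && x\in\R. \label{IC}
\end{align}
The only assumption is that $q_0\in C^\infty(\R)$. By a \emph{smooth solution} we mean a $C^\infty$ function that satisfies \eqref{NLS} pointwise. No growth, decay or periodicity condition is imposed on $q_0$, on $q$ or on their derivatives.

The conserved quantities of \eqref{NLS} are then infinite in general. Since the speed of propagation is infinite too, it is not clear that a solution exists, even for a short time. We answer two questions.
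\begin{enumerate}
\item Does \eqref{NLS}--\eqref{IC} have a smooth solution for every $q_0\in C^\infty(\R)$?
\item Which states can smooth solutions reach from $q_0$ at a time $T>0$?
\end{enumerate}
The second question is a controllability problem, in which the behavior of $q$ at $x=\pm\infty$ plays the role of the control. Both are settled by an interpolation theorem.

\begin{theorem}\label{thm1}
Let $\cT\subset\R$ have finitely many points in each bounded interval, and let a function $q_s\in C^\infty(\R)$ be given for each $s\in\cT$. Then \eqref{NLS} has a solution $q\in C^\infty(\R^2)$ such that
\[
q(x,s)=q_s(x),\qquad \forall x\in\R,\ \forall s\in\cT .
\]
\end{theorem}

The choices $\cT=\{0\}$ and $\cT=\{0,T\}$ give global existence and \emph{global exact controllability in any time}.

\begin{corollary}\label{cor1}
For every $q_0\in C^\infty(\R)$, the problem \eqref{NLS}--\eqref{IC} has a solution $q\in C^\infty(\R^2)$. Given $T>0$ and $q_T\in C^\infty(\R)$, it can be chosen so that $q(\cdot,T)=q_T$.
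\end{corollary}

The defocusing equation
\begin{equation}\label{dNLS}
i\p_tq+\p_x^2q-2|q|^2q=0
\end{equation}
is usually the easier one for global existence. Here the roles are reversed. Existence fails even locally in time, and even on a half-line with no boundary condition.

\begin{theorem}\label{thm2}
Let $w:\R\to(0,+\infty)$ be continuous. There exists $q_0\in C^\infty(\R)$ with $|q_0|\le w$ such that, for every $T>0$, equation \eqref{dNLS} has no solution $q\in C^\infty([0,+\infty)\times[0,T])$ with $q(x,0)=q_0(x)$ for $x\ge0$.
\end{theorem}

For the linear Schr\"odinger equation, solvability with arbitrary smooth data follows from H\"ormander's theory of the characteristic Cauchy problem \cite{Hor}. Rosier \cite{Ros} proved the exact controllability of the linear Korteweg--de Vries and Schr\"odinger equations on a half-line, by solutions whose growth at infinity is not restricted. Theorem \ref{thm1} is a nonlinear, large data counterpart of these results. The controllability theorems for \eqref{NLS} that we know of use a boundary input, a source term or a potential; see for instance \cite{RZ,Lau}, and \cite{torus} for a recent global result in small time on the torus.

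The Cauchy problem is globally well-posed in $L^2(\R)$ \cite{Tsu}. Global existence for data that do not decay was raised as a problem by Dodson, Soffer and Spencer \cite{DSS1,DSS2}, and there has been much recent progress for bounded data. Klaus \cite{Kla} treated the defocusing equation in the modulation space $M^{\infty,1}(\R)$. Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed global flows for nondecaying data with uniformly controlled derivatives. Athanassoulis \cite{Ath} treated the focusing equation in the Zhidkov space. For growing data, Gonzalez \cite{Gon} observed that no solution has an asymptotic expansion at infinity starting with a positive power of $|x|$. To our knowledge, even local existence for all smooth data was open.

\begin{remark}
\begin{enumerate}
\item In the classes that they cover, the well-posedness results above give uniqueness and estimates. Theorem \ref{thm1} gives no estimate, and it shows that uniqueness in $C^\infty(\R^2)$ fails for \emph{every} datum. Nonuniqueness caused by the behavior at infinity goes back to Tychonoff \cite{Tyc}; see \cite{CK} for the Korteweg--de Vries equation.
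\item The proof uses integrability, so it does not cover other powers. The Marchenko equation and its use without decay at $-\infty$ are classical \cite{ZS,ARS}; for the Hankel operator formalism, see \cite{Pop,DMSW}. The focusing sign makes this equation solvable for data of any size. Domrin \cite{Dom} used a similar positivity to extend real analytic solutions of \eqref{NLS} to all $x\in\R$.
\item For linear equations, the passage from a Runge theorem to global solvability is Malgrange's scheme \cite{Mal}, also followed in \cite{Ros}. For a nonlinear equation, each approximation may create very large waves outside the region already treated, and the cost of the next correction depends on these waves. We avoid this circularity by making the corrections on the linear side of the Marchenko transform. The nonlinear map is then inverted only at the prescribed times, where the states are fixed in advance.
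\end{enumerate}
\end{remark}

Section \ref{sec2} contains applications of Theorem \ref{thm1}. In Section \ref{sec3} we prove an approximation result on half-lines for the linear equation (Proposition \ref{runge}). Section \ref{sec4} deals with the transform that sends linear solutions to solutions of \eqref{NLS}; all the properties that we need are proved there. Theorems \ref{thm1} and \ref{thm2} are established in Section \ref{sec5}. The Appendix recalls the construction of the Weyl function.

\section{Examples}\label{sec2}

\subsection{Growing or oscillating data}
Corollary \ref{cor1} gives global smooth solutions for $q_0(x)=x$, for $q_0(x)=e^{x^2}$, and for the bounded function $q_0(x)=\exp(ie^{x})$. It also applies to the data of Theorem \ref{thm2}. These are trains of small wave packets travelling faster and faster towards the origin, in the spirit of dispersive blow-up \cite{BS}. The loss of smoothness that they cause can be prevented from infinity for \eqref{NLS}, but not for \eqref{dNLS}.

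\subsection{Transitions between trajectories}

\begin{corollary}\label{cor2}
Let $T>0$.
\begin{enumerate}
\item If $q^-,q^+\in C^\infty(\R^2)$ solve \eqref{NLS}, there is a smooth solution equal to $q^-$ for $t\le0$ and to $q^+$ for $t\ge T$.
\item Every $q_0\in C^\infty(\R)$ is the initial datum of a smooth solution which is $T$-periodic in time, and of a smooth solution which vanishes for $|t|\ge T$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{NLS}, each derivative $\p_t^k\p_x^lq$ is a polynomial in the space derivatives of $q$ and $\bar q$. Hence two smooth solutions on adjacent closed time strips, with the same trace on the common line, form a smooth solution. For (1), we join $q^-(\cdot,0)$ to $q^+(\cdot,T)$. For (2), we join $q_0$ to itself and extend by periodicity, or we prescribe the states $0,q_0,0$ at the times $-T,0,T$ and extend by zero.
\end{proof}

For instance, the plane wave $e^{2it}$ can turn exactly into the soliton $e^{it}/\cosh x$ in an arbitrarily short time.

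\subsection{The binormal flow and the Heisenberg equation}
A vortex filament $\gamma(\cdot,t):\R\to\R^3$ moves by the binormal flow if
\begin{equation}\label{BF}
\p_t\gamma=\p_x\gamma\wedge\p_x^2\gamma,\qquad |\p_x\gamma|=1 .
\end{equation}
Its tangent $\mathbf t=\p_x\gamma$ then solves the Heisenberg equation $\p_t\mathbf t=\mathbf t\wedge\p_x^2\mathbf t$.

\begin{theorem}\label{thm3}
Let $\cT$ be as in Theorem \ref{thm1}, and let $\gamma_s:\R\to\R^3$, $s\in\cT$, be smooth curves parametrized by arc length. Then \eqref{BF} has a smooth solution on $\R^2$ such that, for each $s\in\cT$, $\gamma(\cdot,s)$ is the image of $\gamma_s$ under an orientation-preserving isometry.

In particular, every such curve is the initial datum of a global smooth binormal flow, and every smooth map $\R\to\mathbb S^2$ is the initial datum of a global smooth solution of the Heisenberg equation.
\end{theorem}

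\begin{proof}
We use Hasimoto's transform \cite{Has}. For a direct orthonormal frame $(\mathbf t,e_1,e_2)$, put $\mathbf n=e_1+ie_2$ and consider the system
\begin{align}
\p_x\mathbf t&=2\Re(\bar q\,\mathbf n), & \p_x\mathbf n&=-2q\,\mathbf t, \label{fr1}\\
\p_t\mathbf t&=2\Im(\p_x\bar q\,\mathbf n), & \p_t\mathbf n&=-2i\,\p_xq\,\mathbf t+2i|q|^2\mathbf n. \label{fr2}
\end{align}
A parallel normal frame along $\gamma_s$ satisfies \eqref{fr1} for some $q_s\in C^\infty(\R)$. Let $q$ be given by Theorem \ref{thm1}. The compatibility condition of \eqref{fr1}--\eqref{fr2} is \eqref{NLS}, so this linear system has a solution on $\R^2$ with values in direct orthonormal frames. As $\mathbf t\wedge\mathbf n=-i\mathbf n$, we have $\p_t\mathbf t=\p_x(\mathbf t\wedge\p_x\mathbf t)$. Hence there is $\gamma$ with $\p_x\gamma=\mathbf t$ and $\p_t\gamma=\mathbf t\wedge\p_x\mathbf t$. At time $s$, the frames of $\gamma(\cdot,s)$ and of $\gamma_s$ solve the same system \eqref{fr1}, so they differ by a constant rotation. The last assertion follows from the invariance of \eqref{BF} under rotations and translations.
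\end{proof}

\section{Approximation on half-lines for the linear equation}\label{sec3}

\subsection{Statement of the approximation result}
We write $\cS$ for the Schwartz space on $\R$, and we set
\[
P=i\p_t+\p_x^2,\qquad {}^tP=-i\p_t+\p_x^2,\qquad U(t)=e^{it\p_x^2}.
\]
For $a\in\R$, let $\cS_a$ be the quotient of $\cS$ by the closed subspace of functions that vanish on $[a,+\infty)$. It is a Fr\'echet space. If $f_l,f\in\cS$ and $f_l\to f$ in $\cS_a$, the $f_l$ can be modified on $(-\infty,a)$ so as to converge to $f$ in $\cS$.

The next result says that a free wave can be made almost arbitrary on finitely many half-lines, while it stays almost zero on a half-strip. For Runge theorems on bounded sets, see \cite{EP}.

\begin{proposition}\label{runge}
Let $b<a$, let $J$ be a compact interval, and let $t_1,\dots,t_n$ be distinct real numbers. Let $f_1,\dots,f_n\in\cS$, with $f_j=0$ on $[a,+\infty)$ whenever $t_j\in J$. Then there is a sequence $(\phi_l)$ in $\cS$ such that
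\[
U(\cdot)\phi_l\to0\ \text{ in } C(J;\cS_a),\qquad U(t_j)\phi_l\to f_j\ \text{ in }\cS_b\quad(1\le j\le n).
\]
\end{proposition}

Choosing an interval $J$ that contains no $t_j$, we see in particular that
\begin{equation}\label{dense}
\{(U(t_1)\phi,\dots,U(t_n)\phi):\ \phi\in\cS\}\ \text{ is dense in }(\cS_b)^n .
\end{equation}
The proof is by duality and rests on two uniqueness properties.

\subsection{Uniqueness in the space variable}

\begin{lemma}\label{uniq1}
Let $v\in\cS'(\R^2)$ be supported in a strip $\{|t|\le T\}$. If ${}^tPv=0$ in $\{x<b\}$, then $v=0$ in $\{x<b\}$.
\end{lemma}

\begin{proof}
After a convolution with a test function of small support, which changes $b$ and $T$ slightly, we may assume that $v$ is smooth with polynomial growth. The function $\tilde v(x,\tau)=\int e^{it\tau}v(x,t)\,dt$ is entire in $\tau$, and $\p_x^2\tilde v=\tau\tilde v$ for $x<b$. For $\tau=\kappa^2$ with $\kappa>0$, the polynomial growth as $x\to-\infty$ excludes the solution $e^{-\kappa x}$. Thus
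\[
\p_x\tilde v(x,\kappa^2)=\kappa\,\tilde v(x,\kappa^2),\qquad x<b .
\]
Both sides are entire in $\kappa$. The left-hand side is even and the right-hand side is odd, so both vanish.
\end{proof}

The second lemma is a case of Holmgren's theorem. We prove it by solving the Cauchy problem in $x$ with Gevrey data in $t$, by the series of \cite{Tyc}.

\begin{lemma}\label{uniq2}
Let $\Omega=(-\infty,x_0)\times J'$, where $J'$ is an open interval. If $v\in\mathcal D'(\Omega)$ satisfies ${}^tPv=0$ and vanishes for $x<b$, for some $b\in\R$, then $v=0$.
\end{lemma}

\begin{proof}
Take $\alpha\in C_c^\infty(-\infty,x_0)$, and $\theta\in C_c^\infty(J')$ with $|\theta^{(k)}|\le C^{k+1}(k!)^{3/2}$ for all $k$. The series
\[
W(x,t)=\sum_{k\ge0}(-i)^k\theta^{(k)}(t)\int_x^{\infty}\frac{(y-x)^{2k+1}}{(2k+1)!}\,\alpha(y)\,dy
\]
converges in $C^\infty(\R^2)$, and $PW=\alpha\otimes\theta$. Let $\chi(x)$ be a smooth function equal to $0$ near $-\infty$, and to $1$ on a neighborhood of $[b,+\infty)\cup\operatorname{supp}\alpha$. Then $\chi W\in C_c^\infty(\Omega)$, and $P(\chi W)-\alpha\otimes\theta$ is supported in $\{x<b\}$. Hence $v(\alpha\otimes\theta)=v(P(\chi W))=0$. Such products span a dense subspace of $C_c^\infty(\Omega)$.
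\end{proof}

\begin{proof}[Proof of Proposition \ref{runge}]
Let $(\mu,\nu_1,\dots,\nu_n)$ be a continuous linear form on the space $C(J;\cS_a)\times(\cS_b)^n$. For $W\in C(\R;\cS)$, set
\[
\Lambda(W)=\mu(W)+\sum_{j=1}^n\nu_j(W(t_j)).
\]
Assume that $\Lambda(U(\cdot)\phi)=0$ for all $\phi\in\cS$. By the Hahn--Banach theorem, it suffices to show that $\nu_j(f_j)=0$ for each $j$.

The number $\Lambda(W)$ depends only on the restriction of $W$ to the closed set
\[
\Sigma=\big([a,+\infty)\times J\big)\cup\bigcup_{j=1}^n\big([b,+\infty)\times\{t_j\}\big),
\]
which lies in some strip $\{|t|\le T\}$. Define $v\in\cS'(\R^2)$ by
\[
v(\Theta)=\Lambda\Big(t\mapsto-i\int_0^tU(t-s)\Theta(\cdot,s)\,ds\Big).
\]
Then $v$ is supported in $\{|t|\le T\}$. For $W\in C_c^\infty(\R^2)$, Duhamel's formula gives
\[
v(PW)=\Lambda\big(W-U(\cdot)W(0)\big)=\Lambda(W).
\]
Thus ${}^tPv=\Lambda$, and Lemma \ref{uniq1} shows that $v=0$ for $x<b$. Every point outside $\Sigma$ belongs to an open half-strip $(-\infty,x_0)\times J'$ disjoint from $\Sigma$. By Lemma \ref{uniq2}, $v$ is supported in $\Sigma$.

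Consider now a point $(x_0,t_j)\notin[a,+\infty)\times J$. Near this point, $v$ is supported in the line $t=t_j$, so that $v=\sum_{k=0}^Nv_k\otimes\delta^{(k)}_{t_j}$ for some distributions $v_k$ in $x$. Moreover ${}^tPv=\nu_j\otimes\delta_{t_j}$ there. The coefficient of $\delta_{t_j}^{(N+1)}$ gives $v_N=0$, and by descending induction $v=0$. Hence $\nu_j=0$ near $x_0$.

It follows that $\nu_j=0$ if $t_j\notin J$. If $t_j\in J$, then $\nu_j$ is supported in $[a,+\infty)$, and $\nu_j(f_j)=\lim_{\varepsilon\to0^+}\nu_j(f_j(\cdot+\varepsilon))=0$.
\end{proof}

\section{Correspondence between the linear equation and the cubic equation}\label{sec4}

\subsection{The Marchenko transform}
We use the notations $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$, $\tau_xf=f(x+\cdot)$, $L^2_+=L^2(0,+\infty)$, and $\langle u,v\rangle=\int_0^\infty uv$ (without conjugation). For $g\in\cS$, the Hankel operator
\[
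H_g\psi(y)=\int_0^\infty g(y+z)\psi(z)\,dz,\qquad y\ge0,
\]
is bounded on $L^2_+$, with adjoint $H_{\bar g}$, and
\begin{equation}\label{Hb}
\|H_g\|\le\min\big(\|\hat g\|_{L^\infty},\ \|g\|_{L^1(0,+\infty)}\big).
\end{equation}
The operator
\[
\cM_g(u,v)=(u-H_gv,\ v+H_{\bar g}u)
\]
on $L^2_+\times L^2_+$ is the identity plus a skew-adjoint operator. It is therefore invertible, and $\|\cM_g^{-1}\|\le1$. This is where the focusing sign is used.

\begin{definition}
For $f\in\cS$ and $x\in\R$, let $g=\tau_xf$, and let $K(x,\cdot),L(x,\cdot)\in L^2_+$ solve
\begin{equation}\label{GLM}
\cM_g(K,L)=(g,0),\quad\text{that is,}\quad K=g+H_gL,\quad L=-H_{\bar g}K .
\end{equation}
We set
\begin{equation}\label{defQ}
\cQ f(x)=K(x,0)=f(x)+\cN f(x),\qquad \cN f(x)=\langle\tau_xf,L(x,\cdot)\rangle .
\end{equation}
We denote by $\cE$ the set of the functions $(x,t)\mapsto\cQ(U(t)\phi)(x)$ with $\phi\in\cS$.
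\end{definition}

By \eqref{GLM}, $K$ and $L$ are Schwartz functions of $y\in[0,+\infty)$. They depend smoothly on $x$, and on any parameter on which $f$ depends smoothly. We shall often use the following \emph{locality property}: $\cQ f(x)$ depends only on the restriction of $f$ to $[x,+\infty)$.

\begin{proposition}\label{propE}
Every $q\in\cE$ is a smooth solution of \eqref{NLS} on $\R^2$. Moreover, the function $(x,t)\mapsto q(-x,t)$ also belongs to $\cE$.
\end{proposition}

This follows from the next two lemmas, which are versions of classical facts of inverse scattering.

\begin{lemma}\label{lemZS}
Let $f\in\cS$, $q=\cQ f$ and $\ell(x)=L(x,0)$. Then
\begin{gather}
\p_xK=\p_yK-q\bar L,\qquad \p_xL=q\bar K, \label{ZS}\\
\|K\|^2_{L^2_+}+\|L\|^2_{L^2_+}=\langle\tau_xf,\bar K\rangle=-\ell(x)=\int_x^\infty|q|^2 . \label{mass}
\end{gather}
If $f=U(t)\phi$ with $\phi\in\cS$, then $q$ solves \eqref{NLS}.
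\end{lemma}

\begin{proof}
Write $g=\tau_xf$ and $\cM=\cM_g$. We use the identities
\begin{equation}\label{ibp}
(H_g\psi)'=H_{g'}\psi=-\psi(0)g-H_g\psi',
\end{equation}
and the fact that $\cM$ commutes with the map $\sigma(u,v)=(-\bar v,\bar u)$. The latter gives
\begin{equation}\label{sym}
\cM(-\bar L,\bar K)=(0,\bar g).
\end{equation}
Differentiating \eqref{GLM} and using \eqref{ibp}, we find $\cM(\p_xK-\p_yK,\p_xL)=(0,q\bar g)$. Together with \eqref{sym}, this gives \eqref{ZS}. At $y=0$ we obtain $\ell'=|q|^2$. Since $\ell=-\langle\bar g,K\rangle$ tends to $0$ as $x\to+\infty$, we have $\ell=-\int_x^\infty|q|^2$. The remaining equality in \eqref{mass} is the real part of the scalar product of \eqref{GLM} with $(K,L)$.

Assume now that $\p_tg=ig''$, and put $p=\p_yK|_{y=0}$. Differentiating \eqref{GLM} in $t$ and in $y$, and using \eqref{ibp}, we get
\begin{align}
\cM(\p_tK-i\p_y^2K,\ \p_tL)&=(0,\ ip\bar g-iq\bar g'), \label{dt}\\
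\cM(\p_yK,\ -\p_yL)&=(g'-\ell g,\ -q\bar g). \label{dy}
\end{align}
Applying $\sigma$ to \eqref{dy} gives $\cM(\p_y\bar L,\p_y\bar K)=(\bar qg,\bar g'-\ell\bar g)$. By \eqref{GLM} and \eqref{sym}, the first component of $\cM^{-1}(0,\bar g')$ is thus $\p_y\bar L-\bar qK-\ell\bar L$. Hence \eqref{dt} yields
\[
\p_tK=i\p_y^2K-ip\bar L-iq\,(\p_y\bar L-\bar qK-\ell\bar L).
\]
At $y=0$, this reads
\[
\p_tq=i\big(\p_y^2K-q\,\p_y\bar L-p\ell+q\ell^2+|q|^2q\big).
\]
On the other hand, \eqref{ZS} gives $\p_xq=p-q\ell$ and then, still at $y=0$,
\[
\p_x^2q=\p_y^2K-q\,\p_y\bar L-p\ell+q\ell^2-|q|^2q .
\]
Therefore $\p_tq=i(\p_x^2q+2|q|^2q)$.
\end{proof}

The next lemma exchanges the two ends of the line. It uses the scalar factorization that relates the left and right reflection coefficients (see e.g.\ \cite{Zhou}).

\begin{lemma}\label{lemrefl}
There is a map $f\mapsto f^\sharp$ from $\cS$ to $\cS$ such that
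\[
\cQ f^\sharp(-x)=\cQ f(x),\qquad (U(t)f)^\sharp=U(t)f^\sharp,\qquad\forall x,t\in\R .
\]
\end{lemma}

\begin{proof}
Let $\cA$ be the Banach algebra of the Fourier transforms of functions in $L^1\cap L^2(\R)$. Let $\cA_+$ and $\cA_-$ be the closed subalgebras corresponding to functions supported in $[0,+\infty)$ and in $(-\infty,0]$. They are exchanged by complex conjugation, and also by $\xi\mapsto-\xi$. A product of two elements of $\cA$ is the Fourier transform of a continuous function.

Fix $x$ and put
\[
r=\widehat{\tau_xf},\qquad B(\xi)=\int_0^\infty K(x,y)e^{-iy\xi}dy,\qquad A(\xi)=1+\int_0^\infty L(x,y)e^{iy\xi}dy .
\]
Then \eqref{GLM} is equivalent to
\begin{equation}\label{RH}
B\in\cA_+,\quad A\in1+\cA_-,\quad B-rA\in\cA_-,\quad A+\bar rB\in1+\cA_+ .
\end{equation}
Since $\cM_{\tau_xf}$ is injective, these conditions determine $(A,B)$.

The real function $\log(1+|\hat f|^2)$ is in $\cS$, so it equals $\omega+\bar\omega$ for some $\omega\in\cA_+$ which is smooth with bounded derivatives of all orders. Let $d=e^\omega$. Then $d^{\pm1}\in1+\cA_+$ and $|d|^2=1+|r|^2$. We define $f^\sharp\in\cS$ by
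\[
\widehat{f^\sharp}(-\xi)=\hat f(\xi)\,d(\xi)/\overline{d(\xi)} .
\]
As $d$ depends only on $|\hat f|$, the map $f\mapsto f^\sharp$ commutes with $U(t)$. Set
\[
\tilde r=rd/\bar d,\qquad \tilde A=(A+\bar rB)/d\in1+\cA_+,\qquad \tilde B=(rA-B)/\bar d\in\cA_- .
\]
Then
\begin{equation}\label{RH2}
\tilde B-\tilde r\tilde A=-dB\in\cA_+,\qquad \tilde A+\bar{\tilde r}\tilde B=\bar dA\in1+\cA_- .
\end{equation}
Thus $(\tilde A(-\xi),\tilde B(-\xi))$ satisfies \eqref{RH} with $r$ replaced by $\tilde r(-\xi)$, which is the Fourier transform of $\tau_{-x}f^\sharp$. If $K^\sharp$ denotes the kernel associated with $f^\sharp$, it follows that $B+\tilde B$ is the Fourier transform of the function equal to $K(x,y)$ for $y>0$ and to $K^\sharp(-x,-y)$ for $y<0$. By \eqref{RH2},
\[
B+\tilde B=\tilde r+\tilde r(\tilde A-1)-(d-1)B,
\]
so this function is continuous at $y=0$. Hence $K^\sharp(-x,0)=K(x,0)$.
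\end{proof}

\subsection{A smoothing property}
For an integer $k\ge1$, let $Z_k\subset H^k(\R)$ be the completion of $\cS$ for the norm
\[
\|f\|_{Z_k}=\|(1+|\xi|)^k\hat f\|_{L^2}+\|(1+|\xi|)^k\hat f\|_{L^\infty}.
\]
The operators $U(t)$ and $\tau_x$ are isometries of $Z_k$. The functions of $H^k(\R)$ supported in a fixed compact set embed continuously in $Z_k$. By \eqref{Hb}, the equation \eqref{GLM} and the formula $\cQ f=f+\cN f$ make sense for $f\in Z_1$, and the locality property still holds. From now on, differentiability and dimensions are understood over $\R$.

\begin{lemma}\label{lemsmooth}
Let $I$ be a compact interval and $k\ge1$. The map $\cN:Z_k\to H^{k+1}(I)$ is of class $C^1$, and it is bounded on bounded sets.
\end{lemma}

\begin{proof}
For $g\in Z_1$ and $(K,L)=\cM_g^{-1}(g,0)$, set
\begin{gather*}
\Psi_0(g)=\langle g,L\rangle,\qquad \Psi_1(g)=\langle g',L\rangle,\qquad \Psi_2(g)=\langle g,\bar K\rangle,\\
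\Psi_3(g)=\langle g',\bar K\rangle,\qquad \Psi_4(g)=\langle g',H_{\bar g'}K\rangle .
\end{gather*}
By \eqref{Hb} and the bound $\|\cM_g^{-1}\|\le1$, these are smooth functions on $Z_1$, and all their derivatives are bounded on bounded sets. The linear map $f\mapsto(x\mapsto\tau_xf)$ is bounded from $Z_k$ to $C^{k-1}(I;Z_1)$. Put $\psi_j(x)=\Psi_j(\tau_xf)$. By the chain rule, each map $f\mapsto\psi_j$ is $C^1$ from $Z_k$ to $C^{k-1}(I)$, and bounded on bounded sets.

We have $\cN f=\psi_0$ and $q=\cQ f=f+\psi_0$. We claim that
\begin{equation}\label{psi}
\psi_0'=\psi_1+q\psi_2,\qquad \psi_2'=-|q|^2,\qquad \psi_1'=f'\psi_2+\psi_4+q\psi_3 .
\end{equation}
For $f\in\cS$, this follows from \eqref{ZS}, \eqref{mass} and the integration by parts
\[
\langle g'',L\rangle=-g'(0)\ell-\langle g',\p_yL\rangle,\qquad \p_yL=-H_{\bar g'}K .
\]
It extends to $f\in Z_1$ by density, in the sense of distributions.

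Since $q\in C^{k-1}(I)$, the first two identities give $\psi_0,\psi_2\in C^k(I)$, so that $q\in H^k(I)$. The third one gives $\psi_1\in H^k(I)$. Returning to the first identity, we get $\psi_0\in H^{k+1}(I)$. Each step involves only sums and bounded products, so the $C^1$ dependence and the boundedness are preserved.
\end{proof}

By locality, $\cQ$ thus induces a continuous map from $\cS_a$ to $C^\infty([a,c])$ for all $a<c$.

\subsection{Inversion on a bounded interval}

\begin{proposition}\label{propinv}
Let $b<a<c$ and $f\in\cS$.
\begin{enumerate}
\item The differential $D\cQ(f):Z_1\to H^1(b,c)$ is onto.
\item Let $q\in C^\infty(\R)$ satisfy $q=\cQ f$ on $[a,c]$. Then there is $\tilde f\in\cS$ such that $\tilde f=f$ on $[a,+\infty)$ and $\cQ\tilde f=q$ on $[b,c]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V=\{h\in H^1(b,a):\ h(a)=0\}$. We regard $h\in V$ as an element of $Z_1$, by extending it continuously so that it is affine on $[b-1,b]$ and zero outside $[b-1,a]$. By locality and Lemma \ref{lemsmooth},
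\[
\Phi(h)=\big(\cQ(f+h)-\cQ f\big)\big|_{[b,a]}
\]
defines a $C^1$ map from $V$ to $V$, and $D\Phi(h)$ is the identity plus a compact operator.

Let us check that $D\Phi(h)$ is injective. The derivative $(\dot K,\dot L)$ of $(K,L)$ with respect to $g$ in a direction $\dot g$ satisfies
\[
\cM_g(\dot K,\dot L)=(\dot g+H_{\dot g}L,\ -H_{\bar{\dot g}}K).
\]
Take $\dot g=\tau_x\zeta$ with $\zeta\in V$. The second bound in \eqref{Hb} gives
\[
|(D\cN(f+h)\zeta)(x)|\le C\|\zeta\|_{L^2(x,a)},\qquad x\in[b,a].
\]
If $D\Phi(h)\zeta=0$, then $|\zeta(x)|^2\le C^2\int_x^a|\zeta|^2$, and $\zeta=0$ by Gronwall's lemma. Hence $D\Phi(h)$ is an isomorphism of $V$ for every $h$. Using this for $h=0$, with $a$ replaced by $c+1$, we obtain (1).

The range of $\Phi$ is open by the inverse function theorem. We show that it is closed. Assume that $\Phi(h_l)$ converges in $V$, and put $f_l=f+h_l$ and $p_l=\cQ f_l$. Then $(p_l)$ is bounded in $H^1(b,a)$. By \eqref{mass}, \eqref{psi} and density, the kernels of $f_l$ satisfy, for $x\in[b,a]$,
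\[
\|L(x,\cdot)\|_{L^2_+}^2\le\psi_2(x)=\psi_2(a)+\int_x^a|p_l|^2\le M^2 .
\]
The constant $M$ does not depend on $l$, because $\psi_2(a)$ does not. From \eqref{defQ} and \eqref{psi} we infer that, almost everywhere on $[b,a]$,
\begin{align*}
|f_l(x)|&\le|p_l(x)|+M\|f_l\|_{L^2(x,+\infty)},\\
|f_l'(x)|&\le|p_l'(x)|+M^2|p_l(x)|+M\|f_l'\|_{L^2(x,+\infty)} .
\end{align*}
By Gronwall's lemma, $(h_l)$ is bounded in $V$. Then $(\cN f_l)$ is bounded in $H^2(b,a)$, so a subsequence of $h_l=p_l-f-\cN f_l$ converges in $V$. Thus the range is closed, and $\Phi$ is onto.

Choose $h\in V$ with $\Phi(h)=q-\cQ f$, and let $\tilde f=f+h$. Then $\tilde f=f$ on $[a,+\infty)$, and
\[
\tilde f=q-\cN\tilde f\quad\text{on }[b,c].
\]
If $\tilde f\in H^k(b,c)$, then $\tilde f$ agrees on $[b,+\infty)$ with an element of $Z_k$. By locality and Lemma \ref{lemsmooth}, it follows that $\tilde f\in H^{k+1}(b,c)$. Hence $\tilde f$ is smooth on $[b,+\infty)$. After a modification on $(-\infty,b)$, it belongs to $\cS$.
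\end{proof}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec5}

\subsection{The focusing equation}
The key step enlarges to the left the interval on which the states are \emph{exactly} the prescribed ones, with an arbitrarily small change of the solution on the original rectangle.

\begin{proposition}\label{step}
Let $b<a<c$, let $J$ be a compact interval, let $t_1,\dots,t_n$ be distinct, and let $q_1,\dots,q_n\in C^\infty(\R)$. Assume that $u\in\cE$ satisfies $u(\cdot,t_j)=q_j$ on $[a,c]$ whenever $t_j\in J$. Then there is a sequence $(u_l)$ in $\cE$ such that
\begin{enumerate}
\item $u_l(\cdot,t_j)=q_j$ on $[b,c]$ for all $l$ and all $j=1,\dots,n$;
\item $\p_x^ku_l\to\p_x^ku$ uniformly on $[a,c]\times J$ for every $k\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u(\cdot,t)=\cQ(U(t)\phi)$ and $I=[b,c]$.

\emph{Step 1. Approximate interpolation.} There are $f_1,\dots,f_n\in\cS$ such that
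\[
\cQ f_j=q_j\ \text{ on } I,\qquad f_j=U(t_j)\phi\ \text{ on }[a,+\infty)\ \text{ if } t_j\in J .
\]
For $t_j\in J$, this is Proposition \ref{propinv}(2). For $t_j\notin J$, we modify $q_j$ outside $I$ so that it vanishes on $[c+1,+\infty)$, and we apply the same result with $f=0$ and the points $b<c+1<c+2$.

We apply Proposition \ref{runge} to the functions $f_j-U(t_j)\phi$, and add $\phi$ to the resulting sequence. We obtain $\phi_l\in\cS$ and $h_l=(h_{l,1},\dots,h_{l,n})\in\cS^n$ such that
\begin{gather}
U(\cdot)\phi_l\to U(\cdot)\phi\ \text{ in } C(J;\cS_a), \label{app1}\\
h_{l,j}=U(t_j)\phi_l\ \text{ on }[b,+\infty),\qquad h_{l,j}\to f_j\ \text{ in }\cS . \label{app2}
\end{gather}
The sequence $(\phi_l)$ need not be bounded in $\cS$. The next two steps involve only the convergent sequence $(h_l)$.

\emph{Step 2. Exact interpolation.} Let $Y=H^1(I)^n$, and define a $C^1$ map $G:(Z_1)^n\times Z_1\to Y$ by
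\[
G(h,\psi)=\Big(\cQ\big(h_j+U(t_j)\psi\big)\big|_I\Big)_{1\le j\le n}.
\]
With $f=(f_1,\dots,f_n)$, we have $G(f,0)=(q_1,\dots,q_n)$. Let $\Gamma=D_\psi G(f,0)$, so that $(\Gamma\psi)_j=D\cQ(f_j)U(t_j)\psi$.

We claim that $\Gamma(\cS)$ is dense in $Y$. Indeed, $D\cQ(f_j)$ maps $\cS$ onto a dense subspace of $H^1(I)$, by Proposition \ref{propinv}(1). By locality, this map factors continuously through $\cS_b$. The claim then follows from \eqref{dense}.

Next we build a right inverse of $\Gamma$, using the smoothing effect as in \cite{LT}. By \cite{See}, there is a linear extension operator $E$ which is bounded from $H^k(I)$ to $H^k(\R)$ for every $k$, and whose values are supported in $[b-1,c+1]$. For $z=(z_1,\dots,z_n)\in Y$, put
\[
S_0z=\sum_{j=1}^nU(-t_j)Ez_j .
\]
The operator $S_0$ is bounded from $H^k(I)^n$ to $Z_k$ for every $k\ge1$. For $t\ne0$, the kernel of $U(t)$ is smooth, so $U(t)E$ maps $H^1(I)$ continuously to $C^\infty(I)$. By Lemma \ref{lemsmooth}, $D\cN(f_j)$ is bounded from $Z_1$ to $H^2(I)$. Hence $\Gamma S_0$ is the identity of $Y$ plus a compact operator.

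Let $N$ be the dimension of the kernel of $\Gamma S_0$, which is also the codimension of its closed range. By the claim, there are $\chi_1,\dots,\chi_N\in\cS$ whose images under $\Gamma$ span a complement of this range. Let $\lambda_1,\dots,\lambda_N$ be continuous real linear forms on $Y$ that restrict to a basis of the dual of the kernel, and set
\[
Sz=S_0z+\sum_{r=1}^N\lambda_r(z)\chi_r .
\]
Then $\Gamma S$ is injective and Fredholm of index zero, so it is an isomorphism of $Y$. We apply the implicit function theorem to $(h,z)\mapsto G(h,Sz)$ at $(f,0)$. After discarding finitely many indices $l$, we obtain $z_l\in Y$ with
\begin{equation}\label{exact}
G(h_l,Sz_l)=(q_1,\dots,q_n),\qquad z_l\to0\ \text{ in } Y .
\end{equation}

\emph{Step 3. Regularity of the correction.} On $I$ we have $U(t_j)Sz=z_j+R_jz$, where $R_j:Y\to C^\infty(I)$ is continuous. Since $q_j=f_j+\cN f_j$ on $I$, equation \eqref{exact} reads
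\[
z_{l,j}=(f_j-h_{l,j})-R_jz_l+\cN f_j-\cN\big(h_{l,j}+U(t_j)Sz_l\big)\quad\text{on } I .
\]
Assume that all the $z_l$ belong to $H^k(I)^n$ and tend to $0$ in this space. Then $Sz_l\to0$ in $Z_k$. By Lemma \ref{lemsmooth} and \eqref{app2}, the right-hand side belongs to $H^{k+1}(I)$ and tends to $0$ there. By induction, $z_l\to0$ in $C^\infty(I)^n$. Therefore $Sz_l\in\cS$, and $Sz_l\to0$ in $\cS$.

We can now define $u_l\in\cE$ by
\[
u_l(\cdot,t)=\cQ\big(U(t)(\phi_l+Sz_l)\big).
\]
Property (1) follows from \eqref{app2}, \eqref{exact} and locality. Property (2) follows from \eqref{app1}, the continuity of $\cQ:\cS_a\to C^\infty([a,c])$, and the compactness of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\cT_n=\cT\cap[-n,n]$, a finite set. We construct $u^n\in\cE$, $n\ge1$, such that
\begin{gather}
u^n(\cdot,s)=q_s\ \text{ on }[-n,n],\qquad\forall s\in\cT_n, \label{ind1}\\
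|\p_x^k(u^{n+1}-u^n)|\le2^{-n}\ \text{ on }[-n,n]^2,\qquad 0\le k\le n . \label{ind2}
\end{gather}
To get $u^1$, we apply Proposition \ref{step} with $u=0$, $(b,a,c)=(-1,0,1)$, the times in $\cT_1$, and an interval $J$ disjoint from $\cT_1$.

Assume that $u^n$ is constructed. We apply Proposition \ref{step} with $u=u^n$, $J=[-n,n]$, $(b,a,c)=(-n-1,-n,n)$, and the times in $\cT_{n+1}$. This gives $v\in\cE$ with $v(\cdot,s)=q_s$ on $[-n-1,n]$ for all $s\in\cT_{n+1}$, and
\[
|\p_x^k(v-u^n)|\le2^{-n-1}\ \text{ on }[-n,n]^2,\qquad 0\le k\le n .
\]
By Proposition \ref{propE}, the function $v(-x,t)$ belongs to $\cE$. At each time $s\in\cT_{n+1}$, it equals $q_s(-x)$ for $x\in[-n,n+1]$. We apply Proposition \ref{step} to it, with $(b,a,c)=(-n-1,-n,n+1)$ and the same $J$, times and tolerance. Changing $x$ into $-x$ once more, we obtain $u^{n+1}$.

By \eqref{ind2}, the sequence $(u^n)$ and all its space derivatives converge locally uniformly on $\R^2$. Each $u^n$ solves \eqref{NLS}, so its mixed derivatives are fixed polynomials in the space derivatives of $u^n$ and $\overline{u^n}$. Hence $(u^n)$ converges in $C^\infty(\R^2)$. The limit $q$ solves \eqref{NLS}, and $q(\cdot,s)=q_s$ for all $s\in\cT$ by \eqref{ind1}.
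\end{proof}

\subsection{The defocusing equation}
For a continuous function $q$ on $[0,+\infty)$ and $\Re k>0$, consider the Riccati equation
\begin{equation}\label{ric}
\p_xm=X(m):=km-q+\bar q\,m^2 .
\end{equation}
By Lemma \ref{weyl} below, it has exactly one solution $m$ with $|m|\le1$ on $[0,+\infty)$, called the \emph{Weyl function}. We denote by $m_R$ the solution on $[0,R]$ with $m_R(R)=0$; it also satisfies $|m_R|\le1$. Note that
\begin{equation}\label{diff}
\p_x(m-m_R)=\big(k+\bar q\,(m+m_R)\big)(m-m_R).
\end{equation}

We first derive a necessary condition for solvability. The time evolution of Weyl functions is classical under bounds on the solution (see \cite{SSR}). To dispense with such bounds, we use that the values of $q$ beyond $x=R$ affect $m(0)$ only at the order $e^{-R\Re k}$, an idea familiar from \cite{Sim}.

\begin{lemma}\label{nec}
Let $q\in C^\infty([0,+\infty)\times[0,T])$ solve \eqref{dNLS}, and let $m(x,t,k)$ be the Weyl function of $q(\cdot,t)$. Then, for every large enough $\eta>0$,
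\[
m(0,0,\eta-i\xi)=O(1/\xi)\qquad\text{as }\xi\to+\infty .
\]
\end{lemma}

\begin{proof}
Put
\[
F(m)=i\big[(k^2-2|q|^2)m-(kq+\p_xq)+(k\bar q-\p_x\bar q)m^2\big].
\]
Comparing the coefficients of the powers of $m$, we see that \eqref{dNLS} is equivalent to the polynomial identity $\p_tX+F\,\p_mX=\p_xF+X\,\p_mF$. Consequently, $e_R=\p_tm_R-F(m_R)$ satisfies
\[
\p_xe_R=(k+2\bar q\,m_R)e_R,\qquad e_R|_{x=R}=i(kq+\p_xq)|_{x=R}.
\]
From this and \eqref{diff}, we obtain at $x=0$, for all $t\in[0,T]$ and $\Re k>0$,
\[
|e_R|\le C_R(1+|k|)e^{-R\Re k},\qquad |m-m_R|\le C_Re^{-R\Re k}.
\]
From now on $x=0$. Fix $t$ and set
\[
\Delta(k)=\frac1{(1+k)^2}\Big(m(0,t,k)-m(0,0,k)-\int_0^tF(m)\,ds\Big).
\]
This function is holomorphic in $\{\Re k>0\}$ and bounded there by some constant $M$. The previous estimates show that $e^{Rk}\Delta(k)$ is bounded for each $R$. By the Phragm\'en--Lindel\"of principle, $|e^{Rk}\Delta(k)|\le M$. Letting $R\to+\infty$, we get $\Delta=0$. Thus $\p_tm=F(m)$ at $x=0$.

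Let $\rho=m-q/k$. Since $|m|^2\le|m|\le|\rho|+|q|/|k|$, there is $C_0\ge1$ such that
\[
|\p_t\rho-ik^2\rho|\le C_0(1+|k||\rho|),\qquad t\in[0,T],\ |k|\ge1 .
\]
Take $k=\eta-i\xi$ with $\xi\ge\eta\ge2C_0$. Then $\Re(ik^2)=2\eta\xi$ and $C_0|k|\le\eta\xi$, so that $\p_t|\rho|\ge\eta\xi|\rho|-C_0$ almost everywhere. It follows that
\[
|\rho(0)|\le\frac{C_0}{\eta\xi}+e^{-\eta\xi T}|\rho(T)| .
\]
As $\rho(T)$ is bounded, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$, and let
\[
q_0(x)=\sum_{n\ge1}\varepsilon_n\,e^{-i\xi_n(x-n)}\chi(x-n).
\]
We choose $\varepsilon_n>0$ so small that $|q_0|\le w$, $\varepsilon_1\le1/2$ and $\varepsilon_{n+1}\le\varepsilon_n/(n+1)$. Then $\|q_0\|_{L^1}\le1$ and $\sum_{j>n}\varepsilon_j=o(\varepsilon_n)$. The number $A_n=\|q_0'\|_{L^1(0,n)}$ does not depend on $\xi_j$ for $j\ge n$, so we may define inductively
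\[
\xi_n=e^{n^2}(1+A_n)/\varepsilon_n .
\]

Fix any $\eta>0$, and let $m$ be the Weyl function of $q_0$ at $k=\eta-i\xi_n$. Since $m$ is bounded, \eqref{ric} gives
\[
m(x)=\int_x^\infty e^{-k(y-x)}\big(q_0-\bar q_0m^2\big)(y)\,dy .
\]
Hence $m=O(\varepsilon_n)$ on $[n,+\infty)$. Using the formula again, we get, as $n\to\infty$,
\[
m(n)=\varepsilon_n\big(c_\eta+o(1)\big),\qquad c_\eta=\int_0^1e^{-\eta y}\chi(y)\,dy>0 .
\]
By \eqref{diff} with $R=n$, we have $|m(0)-m_n(0)|\ge e^{-\eta n-2}|m(n)|$.

The function $m_n$ satisfies the same integral equation, with upper limit $n$. An integration by parts in the term $q_0$ gives
\[
|m_n(x)|\le\frac{3A_n}{\xi_n}+\int_x^n|q_0||m_n|,\qquad 0\le x\le n,
\]
so that $|m_n(0)|\le3eA_n/\xi_n$ by Gronwall's lemma. Altogether,
\[
\xi_n|m(0)|\ge\big(c_\eta+o(1)\big)e^{n^2-\eta n-2}(1+A_n)-3eA_n\longrightarrow+\infty .
\]
This holds for every $\eta>0$. By Lemma \ref{nec}, $q_0$ is not the initial datum of a smooth solution of \eqref{dNLS} on $[0,+\infty)\times[0,T]$, whatever $T>0$.
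\end{proof}

\appendix

\section{A lemma on the Weyl function}

The following statement is the classical limit point property of Dirac operators. Its short proof is given for completeness.

\begin{lemma}\label{weyl}
Let $q$ be continuous on $[0,+\infty)\times[0,T]$ and let $\Re k>0$. For each $t$, the solution $m_R$ of \eqref{ric} with $m_R(R)=0$ exists on $[0,R]$, and $|m_R|\le1$. There is exactly one solution $m$ of \eqref{ric} with $|m|\le1$ on $[0,+\infty)$. It is continuous in $(x,t,k)$ and holomorphic in $k$.
\end{lemma}

\begin{proof}
Along any solution of \eqref{ric},
\[
\p_x|m|^2=2\Re k\,|m|^2-2\Re(q\bar m)(1-|m|^2),
\]
which is positive when $|m|=1$. The closed unit disc is thus invariant as $x$ decreases. This gives the assertion on $m_R$. By Ascoli's theorem, a subsequence of $(m_R)$ converges as $R\to+\infty$ to a solution $m$ with $|m|\le1$.

Given such a solution, put $y_2=\exp\big(-\int_0^x(k/2+\bar qm)\big)$ and $y_1=my_2$. Then
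\[
y_1'=\tfrac k2y_1-qy_2,\qquad y_2'=-\bar qy_1-\tfrac k2y_2,
\]
and $(|y_2|^2-|y_1|^2)'=-\Re k\,(|y_1|^2+|y_2|^2)$. Since $|y_2|\ge|y_1|$, both functions belong to $L^2(0,+\infty)$. The Wronskian of two such pairs is constant and integrable, so it vanishes. This proves uniqueness.

Uniqueness and Ascoli's theorem show that $m$ is continuous in $(x,t,k)$ and that the whole family $m_R$ converges to $m$. The $m_R$ are holomorphic in $k$ and uniformly bounded, so $m$ is holomorphic in $k$.
\end{proof}

\end{document}
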